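# The supremum of Perelman's entropy in a Kähler class and the optimal degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Inoue's minimax conjecture. On every polarized manifold, the supremum of Perelman's steady or expander entropy over the Kähler class equals the infimum of the non-Archimedean μ-entropy over test configurations. For the expander entropy, all minimizing sequences of test configurations converge to one canonical geodesic ray, the optimal degeneration. The proof uses a variational problem for the short-time Kähler–Ricci flow, viewed as a map between two Kähler classes. We also prove the conjectured uniqueness of $\mu^\lambda$-cscK metrics for $\lambda\le0$.

## 1. Introduction

Let $X$ be a connected complex projective manifold of dimension $n$, and let $L$ be an ample $\mathbb Q$-line bundle. Write $dd^c=i\partial\bar\partial$. For a Kähler form $\omega$ put
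$$S(\omega)=\operatorname{tr}_\omega\operatorname{Ric}\omega,\quad \Delta=\operatorname{tr}_\omega dd^c,\quad |\partial f|^2=\operatorname{tr}_\omega(i\partial f\wedge\bar\partial f),\quad dV_\omega=\frac{\omega^n}{(2\pi)^nn!}.$$
For $\omega\in2\pi c_1(L)$ the total volume is $V=L^n/n!$, and $\bar S$ denotes the average scalar curvature. For $\tau\ge0$, Perelman's functionals are
$$\mathcal F(\omega,f)=\int_X(S(\omega)+|\partial f|^2)e^fdV_\omega,\qquad \mathcal W_\tau(\omega,f)=\mathcal F(\omega,f)+\tau\int_Xfe^fdV_\omega,$$
$$\mu_\tau(\omega)=\inf\Big\{\mathcal W_\tau(\omega,f):\int_Xe^fdV_\omega=1\Big\}.$$
Up to normalization, $\mu_0$ is Perelman's $\lambda$-invariant and $\mu_\tau$, for $\tau>0$, is the expander entropy.

Inoue [I1] introduced $\mu^\lambda$-cscK metrics. For $\lambda=-\tau$, these are the metrics for which $\mathcal W_\tau(\omega,\cdot)$ has a critical point $f$ with holomorphic gradient. They are exactly the maximizers of $\mu_\tau$ in the Kähler class [I2]. They need not exist. The central questions of the theory are then what the supremum of $\mu_\tau$ is, and what replaces the maximizer.

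Let $(\mathcal X,\mathcal L)$ be a normal ample test configuration, with Duistermaat–Heckman measure $\mathrm{DH}_{\mathcal L}$ of mass $V$. For $b>0$ put
$$Z_b(\mathcal L)=\int_{\mathbb R}e^{-x/b}\,\mathrm{DH}_{\mathcal L}(dx),\qquad H_b(\mathcal L)=-b\log Z_b(\mathcal L),$$
$$W_\tau(\mathcal L,b)=-\frac d{dt}\Big|_{t=0}\log Z_b(\mathcal L+tK^{\log})+\tau\,\partial_bH_b(\mathcal L),\qquad \mu^{\rm NA}_\tau=\inf_{(\mathcal L,b)}W_\tau(\mathcal L,b).$$
Here $K^{\log}$ is the relative log canonical divisor, and $Z_b$ is extended to all divisors as an equivariant intersection number (§3). Inoue's non-Archimedean μ-entropy, with scaling parameter $1/b$, is $-2\pi(W_\tau+n\tau)$. In [I2, I3] the metrics lie in $c_1(L)$, so there $\lambda=-2\pi\tau$.

### Results

**Theorem A.** *For every polarized manifold and every $\tau\ge0$,*
$$\sup_{\omega\in2\pi c_1(L)}\mu_\tau(\omega)=\mu_\tau^{\rm NA}.$$

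The supremum is over smooth Kähler metrics. This is the equality conjectured in [I2, Conjecture 1.8] and [I4, §1.2]; see also [I3, Conjecture 1.14].

A pair $\Lambda=(\mathcal L,b)$ defines a geodesic ray $\ell^\Lambda$. To obtain it, slow down the Phong–Sturm ray of $\mathcal L$ by the factor $b$. Then add a linear function of time so that the initial velocity $x$ satisfies $\int e^{-x}dV=1$. Geodesic rays in the Mabuchi completion, modulo parallelism, form a complete metric space for $d(\ell,\ell')=\lim_{s\to\infty}d_2(\ell_s,\ell'_s)/s$ [DaL].

**Theorem B.**

1. *For $\tau>0$ there is a unique ray $\ell^\tau$ such that $\ell^{\Lambda_j}\to\ell^\tau$ whenever $W_\tau(\Lambda_j)\to\mu^{\rm NA}_\tau$. More precisely, there is $C=C(X,L)$ such that*
$$d(\ell^\Lambda,\ell^\tau)^4\le\frac C\tau\big(W_\tau(\Lambda)-\mu_\tau^{\rm NA}\big)\qquad\text{whenever }W_\tau(\Lambda)\le\mu_\tau^{\rm NA}+1.$$
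2. *The ray $\ell^\tau$ is $\operatorname{Aut}(X,L)$-invariant and is the ray of a non-Archimedean metric of finite energy. Its initial velocity $x$ is bounded above, and $e^{-x}\in L^{n/(n-1)}$ (any finite exponent if $n=1$).*
3. *As $\tau\downarrow0$, the rays $\ell^\tau$ converge to a ray $\ell^0$. There are $W_0$-minimizing sequences whose entropies $\partial_bH_b$ tend to the least possible limit, and all such sequences converge to $\ell^0$.*

We do not prove that $\ell^\tau$ comes from a finitely generated filtration, and we make no claim for $\tau<0$.

The last result is [I2, Conjecture 1.1]. Its proof is short and independent of the rest of the paper.

**Theorem C.** *For $\lambda\le0$, any two $\mu^\lambda$-cscK metrics in a Kähler class of a compact Kähler manifold differ by an automorphism.*

### Previously known results

Inoue [I2] proved the inequality $\le$ in Theorem A, and equality when a $\mu^\lambda$-cscK metric exists. For toric varieties he proved Theorem C and the existence and uniqueness of a toric optimizer, with the same entropy selection at $\tau=0$ [I4]. Lahdili [La] proved Theorem C when the vector field is fixed in advance.

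For $L=-K_X$ and the soliton value $\tau=-1$, the minimax formula is due to Dervan–Székelyhidi [DS], using the long-time limit of the Kähler–Ricci flow [CSW]. Uniqueness of the optimal degeneration in that case is due to Han–Li [HL].

The formal limit $\tau\to\infty$ of Theorem A is Donaldson's conjecture on the Calabi functional [Do]. After work of Xia [Xi], it was recently proved by Hisamoto [Hi2]; see also Li–Wang [LW] and Zhang [Zh]. Combined with [BJ, Tr], the results of [Zh] give metrics of almost constant scalar curvature on K-semistable manifolds, and hence Theorem A in that case. To my knowledge, the general case was open.

### Outline of the proof

The proofs for the Calabi functional use convexity of the K-energy and estimates for the scalar curvature equation. We use neither.

The Kähler–Ricci flow for time $\varepsilon$ defines a map $\Phi$ from potentials on $L-\varepsilon K_X$ to potentials on $L$. We minimize the difference between exponential energies of $\Phi u$ and $u$, taken at a large scale $T$. The Euler–Lagrange equation says that the conjugate heat flow carries one Gibbs measure to another. Perelman's monotonicity formula then bounds $\mu_\tau$ from below at the smooth metric defined by $\Phi u$ (§4). As $T\to\infty$ the minimizers produce a ray, which we convert into test configurations (§§3 and 5).

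Several ingredients are borrowed:

- the decomposition of exponential energies into rooftop envelopes [I3];
- preservation of positivity by the flow in families [Be];
- approximation of rays by multiplier ideals [BBJ];
- the use of the minimal model program on test configurations [LX].

Replacing an entropy by a difference quotient is related in spirit to the Aubin–Yau deformations of [DZ].

## 2. Geodesic velocities and the flow

### 2.1. Velocities

Let $\theta$ be a Kähler form, let $\theta_u=\theta+dd^cu$, and let $\mathcal E^1(\theta)$ be the finite energy class. Put $\mathrm{MA}(u)=\theta_u^n/((2\pi)^nn!)$. Let $E$ be the concave primitive of MA with $E(0)=0$, and let $d_p$ be Darvas' distances, computed with these measures. Write $P(g)$ for the largest $\theta$-psh function below $g$, and $P(u,u')=P(\min(u,u'))$.

We use standard pluripotential theory as in [Da1, DDL]. In particular, elements of $\mathcal E^1$ have zero Lelong numbers, and $E$ is upper semicontinuous in $L^1$. For quasi-continuous $g$, the measure $\mathrm{MA}(P(g))$ is carried by $\{P(g)=g\}$. Moreover,
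$$\int|u-u'|\,\mathrm{MA}(u)\le C_nd_1(u,u'),\tag{2.1}$$
$$\mathrm{MA}(P(u,a))\le 1_{\{P(u,a)=u\}}\mathrm{MA}(u)+1_{\{P(u,a)=a\}}dV_\theta\qquad(a\in\mathbb R).\tag{2.2}$$

For $u\in\mathcal E^1(\theta)$, let $u^r$, $0\le r\le1$, be the geodesic from $0$ to $u$. It is the largest subgeodesic with these endpoints, and it is convex in $r$. Its initial and terminal velocities are
$$v(u)=v_\theta(u)=\inf_{0<r<1}\frac{u^r}r,\qquad w(u)=\sup_{0<r<1}\frac{u-u^r}{1-r}.$$
The map $v$ is increasing and continuous along decreasing sequences. It satisfies
$$v(u+c)=v(u)+c,\quad v(u^r)=rv(u),\quad \int v(u)\,dV_\theta=E(u),\quad\int|v(u)|\,dV_\theta=d_1(0,u).$$
The last two identities extend from smooth potentials by decreasing limits. Since sums of subgeodesics are subgeodesics,
$$v_{\theta+\theta'}(u+u')\ge v_\theta(u)+v_{\theta'}(u'),\qquad v_{c\theta}(cu)=c\,v_\theta(u).\tag{2.3}$$
In particular, for $0<c<1$ we have $v_\theta\ge v_{c\theta}$ and $\mathcal E^1(c\theta)\subset\mathcal E^1(\theta)$.

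If $\chi\ge0$ is continuous and decreasing, then
$$u\mapsto\int\chi(v(u))\,dV_\theta\quad\text{is lower semicontinuous on $\mathcal E^1(\theta)$ for the $L^1$ topology.}\tag{2.4}$$
To see this, compare a convergent sequence $u_j$ with the decreasing sequence $(\sup_{k\ge j}u_k)^*$.

Kiselman's principle gives $\inf_{0<r<1}(u^r-ra)=P(u,a)-a$ [Da1]. Hence, outside $\{u=-\infty\}$,
$$\{P(u,a)=a\}=\{v(u)\ge a\},\qquad\{P(u,a)=u\}=\{w(u)\le a\}.\tag{2.5}$$
It follows that $w(u)\le\sup u$, that $v(P(u,a))=\min(v(u),a)$, and that
$$\int(a-v(u))_+\,dV_\theta=E(a)-E(P(u,a)).\tag{2.6}$$

For a function $x$ on $(X,\theta)$, put $H_b(x)=-b\log\int e^{-x/b}dV_\theta$. This is increasing in $x$ and commutes with adding constants. It is jointly concave and $1$-homogeneous in $(x,b)$.

**Lemma 2.1.** *Let $u,u'\in\mathcal E^1(\theta)$, and let $\theta_u^{\rm ac}$ be the absolutely continuous part of $\theta_u$. Then $\theta_u^{\rm ac}=\theta_{u'}^{\rm ac}$ a.e. on $\{u=u'\}$. The absolutely continuous part of $\theta_u^n$ is $(\theta_u^{\rm ac})^n$.*

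*Proof.* If the Laplacian of a function is a measure, its absolutely continuous part vanishes a.e. on each level set [APR]. Apply this to $u-u'$ in charts, for a spanning family of Hermitian Laplacians with constant coefficients. This proves the first claim.

For bounded $u$, local convolution and Fatou's lemma give $\theta_u^n\ge(\theta_u^{\rm ac})^n$. For general $u$, apply this to $\max(u,-j)$ and use plurifine locality and the first claim.

Conversely, suppose $\theta_u^n\ge g\theta^n$. The mixed Monge–Ampère inequality [BEGZ, Proposition 1.11] gives
$$\theta_u\wedge\beta^{n-1}\ge g^{1/n}(\beta^n/\theta^n)^{1-1/n}\theta^n$$
for every Kähler form $\beta$. Letting $\beta$ range over a countable dense family gives $(\theta_u^{\rm ac})^n\ge g\theta^n$ a.e. ∎

Let $\chi(x)=\int\chi''(a)(a-x)_+\,da$ be a convex function with $\chi'<0$, and set
$$\nu_u=\int_{\mathbb R}\chi''(a)\,1_{\{u<a\}}\mathrm{MA}(P(u,a))\,da.$$
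By (2.2) and (2.5), and because $P(u,a)=u$ for $a\ge\sup u$,
$$|\chi'(\sup u)|\,\mathrm{MA}(u)\le\nu_u\le|\chi'(w(u))|\,\mathrm{MA}(u).\tag{2.7}$$

**Lemma 2.2.**

(a) *If $\chi$ is Lipschitz and $h\in C^\infty(X)$, then*
$$\limsup_{\eta\downarrow0}\frac1\eta\int\big[\chi(v(P(u+\eta h)))-\chi(v(u))\big]dV_\theta\le-\int h\,\nu_u.$$

(b) *If $\mathrm{MA}(u)$ is absolutely continuous, then $w(u)_*\mathrm{MA}(u)=v(u)_*dV_\theta$ and $\nu_u=|\chi'(w(u))|\,\mathrm{MA}(u)$.*

(c) *Let $\psi,\psi'$ be smooth Kähler potentials and let $G=H_b(v(\psi))$. Then $\rho=e^{(G-w(\psi))/b}\mathrm{MA}(\psi)$ is a probability measure, and $H_b(v(\psi'))\le G+\int(\psi'-\psi)\,\rho$.*

For potentials of finite entropy, compare (b) with [DNL2].

*Proof.* Call $a$ *good* if $\{u=a\}$ is null for $\mathrm{MA}(u)+dV_\theta$. All but countably many $a$ are good.

(a) Put $p_\eta=P(\min(u+\eta h,a))$. Concavity of $E$ and the support property of $\mathrm{MA}(p_\eta)$ give
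$$E(p_\eta)-E(p_0)\ge\int(p_\eta-p_0)\,\mathrm{MA}(p_\eta)\ge\int\big[\min(u+\eta h,a)-\min(u,a)\big]\mathrm{MA}(p_\eta).$$
After division by $\eta$, the last integrand is bounded. It equals $h1_{\{u<a\}}$ outside $\{|u-a|\le\eta\|h\|_\infty\}$.

Since $|p_\eta-p_0|\le\eta\|h\|_\infty$, the measures $\mathrm{MA}(p_\eta)$ converge to $\mathrm{MA}(p_0)$ against bounded quasi-continuous functions. For good $a$, approximating the indicator by continuous functions of $u$ gives
$$\liminf_{\eta\downarrow0}\frac{E(p_\eta)-E(p_0)}\eta\ge\int_{\{u<a\}}h\,\mathrm{MA}(p_0).$$
These difference quotients are bounded uniformly in $a$. Integrate against $\chi''(a)\,da$, and use (2.6) and Fatou's lemma.

(b) By Lemma 2.1, the inequality (2.2) is an equality for good $a$:
$$\mathrm{MA}(P(u,a))=1_{\{w(u)\le a\}}\mathrm{MA}(u)+1_{\{v(u)\ge a\}}dV_\theta.$$
Comparing total masses gives the equality of laws. Restricting to $\{u<a\}$ and integrating in $a$ gives the formula for $\nu_u$.

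(c) The measure $\rho$ has mass one by (b). The last display and concavity of $E$ give
$$E(P(\psi',a))-E(P(\psi,a))\le\int_{\{w(\psi)\le a\}}(\psi'-\psi)\,\mathrm{MA}(\psi).$$
After adding a constant to $\psi'$, we may assume $\int(\psi'-\psi)\rho=0$. Integrating against $e^{-a/b}da$ and using (2.6) gives $\int e^{-v(\psi')/b}dV_\theta\ge\int e^{-v(\psi)/b}dV_\theta$, as required. ∎

### 2.2. The flow as a map

Let $\theta_t$ be a smooth solution of $\partial_t\theta_t=-\operatorname{Ric}\theta_t$. It exists as long as its class is Kähler [SW]. Let $\Phi_tu$ be the solution of
$$\partial_tu_t=\log\frac{(\theta_t+dd^cu_t)^n}{\theta_t^n},\qquad u_0=u.$$
By Guedj–Zeriahi [GZ] and Di Nezza–Lu [DNL1, Theorem B], $\Phi_t$ extends to $\mathcal E^1(\theta_0)$ with the following properties for $t>0$:

- $\Phi_tu$ is a smooth Kähler potential for $\theta_t$;
- $\Phi_t$ is increasing and commutes with adding constants;
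- $\Phi_t$ is continuous from $L^1$ to $C^\infty$.

Clearly $\Phi_t0=0$. Let $\Pi_t$ be the solution operator of $\partial_t-\Delta_{\theta_t}$ from time $0$ to time $t$. For $t>0$ it has a smooth positive kernel.

**Lemma 2.3** (cf. [Be]). *For $u\in\mathcal E^1(\theta_0)$ we have $\Phi_t(u^r)\le(\Phi_tu)^r$ and $\Pi_tv_{\theta_0}(u)\le v_{\theta_t}(\Phi_tu)$.*

*Proof.* Let $y$ be a family of smooth solutions depending on $r$, and let dots denote derivatives in $r$. Then $(\partial_t-\Delta)\dot y=0$ and $(\partial_t-\Delta)\ddot y=-|\nabla\bar\nabla\dot y|^2$. Bochner's formula gives
$$(\partial_t-\Delta)(\ddot y-|\partial\dot y|^2)=|\nabla\nabla\dot y|^2\ge0.$$
So the flow preserves smooth subgeodesics.

For a smooth Kähler potential $u$, apply this to Chen's approximate geodesics, which converge to $u^r$ in $C^1$ [Ch]. Their images lie below $(\Phi_tu)^r$. This gives the first claim, and differentiating at $r=0$ before passing to the limit gives the second. The general case follows by decreasing limits. ∎

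## 3. Test configurations

A *model* is a smooth $\mathbb C^*$-equivariant projective modification $\mathcal X\to X\times\mathbb C$ that is an isomorphism over $\mathbb C^*$ and whose central fibre $\mathcal X_0=\sum e_EE$ has simple normal crossing support. If $K_{\mathcal X/X\times\mathbb C}=\sum k_EE$, then
$$K^{\log}=K_{\mathcal X/\mathbb C}+\mathcal X_{0,\rm red}-\mathcal X_0=K_X+\sum a_EE,\qquad a_E=1+k_E-e_E.$$
We consider $\mathbb Q$-divisors $\mathcal M=M+\sum d_EE$ with $M$ pulled back from $X$. We call $\mathcal M$ a *test configuration for $M$* if $M$ is ample and $\mathcal M$ is semiample over $\mathbb C$. These are exactly the pullbacks of normal ample test configurations.

Let $z$ be the coordinate on $\mathbb C$, let $s=-\log|z|^2$, and let $z_E$ be a local equation of $E$. A *potential* of $\mathcal M$ is an $S^1$-invariant function $\varphi=(\varphi_s)_{s\ge0}$ such that $\varphi+\sum d_E\log|z_E|^2$ is locally smooth on $\mathcal X$. For a smooth form $\theta\in2\pi c_1(M)$, both $\Theta=\theta+dd^c\varphi$ and $\dot\varphi=\partial_s\varphi$ extend smoothly across $\mathcal X_0$. Set
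$$Z_b(\mathcal M)=\sum_Ee_E\int_Ee^{-\dot\varphi/b}\frac{\Theta^n}{(2\pi)^nn!}.$$
This is the equivariant intersection number of [I2, I3]. It is independent of the choices, real-analytic in $(\mathcal M,b)$, and agrees with the definition in §1 on test configurations. Since the equivariant class of $\mathcal X_0$ is pulled back from a point,
$$\frac d{dt}\Big|_{t=0}Z_b(\mathcal M+tE)=-\frac1b\int_Ee^{-\dot\varphi/b}\frac{\Theta^n}{(2\pi)^nn!}.\tag{3.1}$$

For a test configuration we always take $\theta$ Kähler and $\Theta\ge0$. There is a unique geodesic ray from $0$ that differs from $\varphi_s$ by a bounded function [PS, BBJ]. Its initial velocity is the bounded function
$$x_\theta(\mathcal M)=\lim_{s\to\infty}v_\theta(\varphi_s)/s,$$
where the limit is uniform. By [Hi1], $x_\theta(\mathcal M)_*dV_\theta=\mathrm{DH}_{\mathcal M}$. Thus $H_b(\mathcal M)=H_b(x_\theta(\mathcal M))$.

The next proposition is due to Inoue [I2]. We give a short proof in the form we need.

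**Proposition 3.1.** *Let $\mathcal L$ be a test configuration for $L$, let $\theta\in2\pi c_1(L)$ be Kähler, and put $f=(H_b(\mathcal L)-x_\theta(\mathcal L))/b$. Then $e^{f/2}\in W^{1,2}$ and $\mathcal W_\tau(\theta,f)\le W_\tau(\mathcal L,b)$. In particular, $\mu_\tau(\theta)\le\mu_\tau^{\rm NA}$.*

*Proof.* Since $\int fe^fdV_\theta=\partial_bH_b(\mathcal L)$, we may take $\tau=0$. As a function of $g=e^{f/2}$, the functional $\mathcal F=\int(Sg^2+4|\partial g|^2)\,dV_\theta$ is lower semicontinuous in $L^2$.

We may assume $\mathcal L$ relatively ample. Indeed, replace it by $(1-\delta)\mathcal L+\delta\mathcal A$, where $\mathcal A$ is a relatively ample test configuration for $L$ on the same model. As $\delta\to0$, the velocities converge uniformly and $W_0$ converges.

Choose a potential $\varphi$ of $\mathcal L$ with $\Theta>0$, and a potential $\kappa$ of $K^{\log}$. If $\alpha$ is a local holomorphic $n$-form on $\mathcal X$, then $\alpha\wedge dz/z$ has logarithmic poles. Hence a smooth $(n,n)$-form on $\mathcal X$ restricts to $O(e^{\kappa_s})\theta^n$ on the fibres.

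Write the flow starting at $\theta$ as $\theta_t=\theta-t\operatorname{Ric}\theta+dd^c\gamma_t$, with $\gamma_0=0$. By the preceding bound, $\varphi_s+t\kappa_s-\gamma_t+Ct$ is a supersolution for small $t$, with $C$ independent of $s$. It therefore dominates $\Phi_t\varphi_s$. Lemma 2.3 now gives $\Pi_tx_\theta(\mathcal L)\le x_{\theta_t}(\mathcal L+tK^{\log})$ for small rational $t$. Thus
$$\frac{Z_b(\mathcal L+tK^{\log})}{Z_b(\mathcal L)}\le\int e^{\Pi_tf}dV_{\theta_t}=1-\int_0^t\mathcal F(\theta_{t'},\Pi_{t'}f)\,dt'.$$
Subtract $1$, divide by $t$, and let $t\to0$, using lower semicontinuity. ∎

The next proposition is the algebraic counterpart of running the flow for time $\varepsilon$.

**Proposition 3.2.** *There is $C=C(X,L,\tau)$ with the following property. Let $\varepsilon>0$ be small and rational, let $b=1+\varepsilon\tau$, and let $\mathcal L'$ be a test configuration for $L'=L-\varepsilon K_X$. Then on some model there is a test configuration $\mathcal L$ for $L$ such that*
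$$\mathcal L\le\mathcal L'+\varepsilon K^{\log},\qquad H_b(\mathcal L)-H_1(\mathcal L')\ge\varepsilon(\mu_\tau^{\rm NA}-C\varepsilon).$$

*Proof. Construction of $\mathcal L$.* Choose a general effective divisor $B\sim_{\mathbb Q}\mathcal L'/\varepsilon$ and a small rational $c>0$. The pair $(\mathcal X,\mathcal X_{0,\rm red}-c\mathcal X_0+B)$ is klt. Its log canonical divisor is $\mathbb Q$-linearly equivalent to $(\mathcal L'+\varepsilon K^{\log})/\varepsilon$, which is big over $\mathbb C$. By [BCHM], its section ring is finitely generated.

The base ideal of a sufficiently divisible multiple is invariant and cosupported on $\mathcal X_0$. Resolve it equivariantly. This changes $K^{\log}$ by an effective exceptional divisor, which does not affect sections. On the new model,
$$\mathcal L'+\varepsilon K^{\log}=\mathcal L+N,$$
where $\mathcal L$ is semiample, $N\ge0$ is supported on $\mathcal X_0$, and $H^0(k\mathcal L+kN)=H^0(k\mathcal L)$ for all divisible $k$.

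Every component $E$ of $N$ is contracted by the morphism to the ample model of $\mathcal L$. Otherwise Serre's theorem on that model would give $H^0(k\mathcal L+E)\ne H^0(k\mathcal L)$ for large divisible $k$. So by (3.1), the derivative of $Z_b$ at $\mathcal L$ in the direction $N$ vanishes.

*The inequality.* Fix a Kähler form $\omega\in2\pi c_1(L)$, independent of $\varepsilon$ and $\mathcal L'$. For rational $t\in[0,1]$ put
$$\mathcal L_t=(1-t)\mathcal L+t\mathcal L',\qquad\omega_t=\omega+t\varepsilon\operatorname{Ric}\omega,\qquad b_t=b-t\varepsilon\tau.$$
By (2.3), $x_t=x_{\omega_t}(\mathcal L_t)$ is pointwise concave in $t$. Computing with the fixed measure $dV_\omega$, we have
$$H_{b_t}(\mathcal L_t)=H_{b_t}\big(x_t-b_t\log(\omega_t^n/\omega^n)\big).$$
The second $t$-derivative of $b_t\log(\omega_t^n/\omega^n)$ is $O(\varepsilon^2)$. Since $H$ is jointly concave and increasing in its function argument, the analytic function $H_{b_t}(\mathcal L_t)-C\varepsilon^2t^2$ is concave. It therefore lies below its tangent line at $t=0$. As $\mathcal L'-\mathcal L=N-\varepsilon K^{\log}$, we get
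$$H_1(\mathcal L')\le H_b(\mathcal L)-\varepsilon b\,W_0(\mathcal L,b)-\varepsilon\tau\,\partial_bH_b(\mathcal L)+C\varepsilon^2.$$
Finally, $bW_0+\tau\partial_bH_b=W_\tau+\varepsilon\tau W_0$, and $W_0\ge\min S(\omega)$ by Proposition 3.1. ∎

## 4. The variational problem

Fix $\varepsilon$, $b$ and $L'$ as in Proposition 3.2. Fix a Kähler–Ricci flow $(\theta_t)_{0\le t\le\varepsilon}$ with $\theta_0\in2\pi c_1(L')$. Put $\theta=\theta_\varepsilon\in2\pi c_1(L)$ and $\Phi=\Phi_\varepsilon$. For large $T$ define
$$\vartheta=(1-T^{-1})\theta_0,\qquad\chi(x)=\int_x^\infty\min(e^{-a/T},T)\,da,$$
$$D(u)=H_{bT}\big(v_\theta(\Phi u)\big)+\int\chi(v_\vartheta(u))\,dV_\vartheta,\qquad u\in\mathcal E^1(\vartheta).$$
Using $\vartheta$ in place of $\theta_0$ makes the initial current $\theta_0+dd^cu$ uniformly positive. We write $\operatorname{Ent}(\sigma|\rho)=\int\log(\sigma/\rho)\,\sigma$.

**Proposition 4.1.** *For large $T$, the functional $D$ has a minimizer $u$, and $d_1(0,u)\le CT$ with $C$ independent of $T$. Put*
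$$\psi=\Phi u,\qquad G=H_{bT}(v_\theta(\psi)),\qquad\rho=e^{(G-w(\psi))/(bT)}\mathrm{MA}(\psi).$$
*Then*
$$\int\min(e^{-v_\vartheta(u)/T},T)\,dV_\vartheta=1.\tag{4.1}$$
*Moreover, for every smooth $f$ such that $\sigma=e^f\mathrm{MA}(\psi)$ has mass one,*
$$\mathcal W_\tau(\theta_\psi,f)\ge\frac G{\varepsilon T}+\tau\operatorname{Ent}(\sigma|\rho).\tag{4.2}$$

*Proof.* Unless indicated otherwise, $u^r$, $v(u)$, $w(u)$ and $\mathrm{MA}(u)$ refer to $\vartheta$.

**Step 1: existence.** The kernel of $\Pi_\varepsilon$ is bounded above and below by positive constants. By Lemma 2.3 and (2.3), at every point of $X$,
$$v_\theta(\Phi u)\ge\Pi_\varepsilon v(u)\ge c\int v(u)_+\,dV_\vartheta-A\int v(u)_-\,dV_\vartheta,$$
with $c,A>0$ independent of $T$. If $T\ge A+c$, then $\chi(x)\ge(A+c)x_--CT$. Hence
$$D(u)\ge c\,d_1(0,u)-CT,\qquad D(0)\le CT.$$
By (2.1), a minimizing sequence subconverges in $L^1$ to an element of $\mathcal E^1(\vartheta)$. The limit is a minimizer by (2.4) and the continuity of $\Phi$. The display gives the bound on $d_1(0,u)$.

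In the rest of the proof, constants may depend on $T$, $u$ and $f$.

**Step 2: the flow near $t=0$.** Put $u_t=\Phi_tu$, $\omega_t=\theta_t+dd^cu_t$ and $dV=dV_{\theta_0}$. For $t>0$ write $dV_{\omega_t}=m_t\,dV$. Let $m_0\,dV$ be the absolutely continuous part of $\mathrm{MA}_{\theta_0}(u)$. By Lemma 2.1, $m_0>0$ a.e., and $m_0\,dV$ dominates the absolutely continuous part of $\mathrm{MA}(u)$. We claim that
$$\omega_t\ge c\,\theta_0,\qquad\liminf_{t\to0}\int\zeta\sqrt{m_t}\,dV\ge\int\zeta\sqrt{m_0}\,dV\quad(0\le\zeta\in C^0(X)).\tag{4.3}$$

First consider a smooth flow whose initial form is at least $\theta_0/(2T)$. The parabolic Schwarz lemma [SW] states that
$$(\partial_t-\Delta)\log\operatorname{tr}_{\omega_t}\theta_0\le C\operatorname{tr}_{\omega_t}\theta_0.$$
It gives $\omega_t\ge c\theta_0$ for $t\le t_0$, with $c,t_0>0$ independent of the flow. Consequently $F=\log m_t$ satisfies
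$$\partial_tF=\Delta F-\operatorname{tr}_{\omega_t}\operatorname{Ric}\theta_0=\Delta F+O(1).$$
For smooth $\zeta>0$, integration by parts yields
$$\frac d{dt}\int\zeta e^{F/2}dV\ge\int\Big(\tfrac14\zeta|\partial F|^2-\tfrac12|\partial\zeta||\partial F|-C\zeta\Big)e^{F/2}dV\ge-C_\zeta.$$

Now $\theta_0+dd^cu\ge\theta_0/T$, and this current has zero Lelong numbers. By Demailly's regularization [De], [Bo, §2], it is a weak limit of cohomologous smooth forms $\ge\theta_0/(2T)$ that converge a.e. to its absolutely continuous part. Continuity of $\Phi_t$ and Fatou's lemma give (4.3) for smooth $\zeta>0$. Uniform approximation gives it for all $\zeta$.

By (4.3), $\partial_tu_t\ge-C$, so $u-Ct\le u_t\le C$. Choose $A$ with $\theta_t\le A\theta_0$. The $u_t$ then form a $d_1$-bounded family in $\mathcal E^1(A\theta_0)$, and (2.1) gives
$$\sup_{0\le t\le\varepsilon}\int|u|\,m_t\,dV<\infty.\tag{4.4}$$

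**Step 3: the Euler–Lagrange equation.** Let $\rho_t$ and $\sigma_t$ be the conjugate heat flows along $\omega_t$ with $\rho_\varepsilon=\rho$ and $\sigma_\varepsilon=\sigma$. Thus
$$\frac d{dt}\int h_t\,\sigma_t=\int(\partial_t-\Delta_{\omega_t})h_t\ \sigma_t,$$
and likewise for $\rho_t$. These are probability measures, and $C^{-1}\sigma_t\le\rho_t\le C\sigma_t$ by the maximum principle. By (4.3), $\Delta_{\omega_t}h$ is bounded for each fixed smooth $h$. So weak limits $\rho_0$ and $\sigma_0$ exist.

For $u'\in\mathcal E^1(\vartheta)$, concavity of $\log\det$ shows that $\Phi_tu'-u_t$ is a subsolution of the heat equation. For every nonnegative conjugate heat flow $\sigma'$ we therefore have
$$\int(\Phi u'-\psi)\,\sigma'_\varepsilon\le\int(\Phi_tu'-u_t)\,\sigma'_t.\tag{4.5}$$

Take $u'=P_\vartheta(u+\eta h)$, with $h$ smooth and $\eta>0$ small. Let $u_j\downarrow u$ be smooth $\vartheta$-Kähler potentials. By Step 2, $\Phi_tu_j+\eta h+nt\log2$ is a supersolution for $t\le t_0$. Hence $\Phi_tu'\le u_t+\eta h+nt\log2$. Lemma 2.2(c) and (4.5) give
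$$H_{bT}(v_\theta(\Phi u'))\le G+\eta\int h\,\rho_0.$$
Minimality and Lemma 2.2(a) imply $\int h\,\rho_0\ge\int h\,\nu_u$. Since $h$ is arbitrary,
$$\rho_0=\nu_u.\tag{4.6}$$

**Step 4: the entropy as $t\to0$.** Write $\sigma_t=e^{f_t}dV_{\omega_t}=p_t\,dV$, and put $Q=S(\omega_t)-2\Delta f_t-|\partial f_t|^2$. The pointwise form of Perelman's monotonicity formula for $\mathcal F$ (see [Pe, §§1 and 9]) states that
$$(-\partial_t-\Delta+S)(Qe^{f_t})\le0.$$
So $Q\le C_0$ for all $t\in(0,\varepsilon]$, for some $C_0\ge0$. Also, $\int Q\,\sigma_t=\mathcal F(\omega_t,f_t)$ is nondecreasing in $t$.

The conjugate heat equation reads $\partial_tf_t=-\Delta f_t-|\partial f_t|^2+S$. Together with $\partial_t\log m_t=-S$, it gives
$$\frac d{dt}\int f_t\,\sigma_t=\mathcal F(\omega_t,f_t)\le\mathcal F(\theta_\psi,f),\tag{4.7}$$
$$\partial_t(2f_t+\log m_t)=Q-|\partial f_t|^2\le C_0.$$

Put $q_t=p_t^2/m_t=e^{2f_t}m_t$. For $t'<t$, the last inequality gives $p_{t'}\ge e^{-C_0t/2}\sqrt{q_tm_{t'}}$. Let $t'\to0$ and use (4.3). Writing $p_0\,dV$ for the absolutely continuous part of $\sigma_0$, we obtain
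$$q_t\le e^{C_0t}\,p_0^2/m_0\quad\text{a.e.}\tag{4.8}$$
By (4.6) and (2.7), $\sigma_0\le C\,\mathrm{MA}(u)$. Hence $p_0\le Cm_0$, and
$$p_t\le C\sqrt{m_0m_t}.\tag{4.9}$$

By Cauchy–Schwarz, (4.9) shows that the $p_t$ are uniformly integrable. Thus $\sigma_0=p_0\,dV$, and $p_t\to p_0$ weakly in $L^1$. Then $\rho_0$ is absolutely continuous, and by (2.7) so is $\mathrm{MA}(u)$. Lemma 2.2(b) now gives
$$\rho_0=\min(e^{-w(u)/T},T)\,\mathrm{MA}(u)\le e^{-w(u)/T}m_0\,dV.\tag{4.10}$$
Taking total masses and using the equality of laws proves (4.1).

By (4.8),
$$f_t=\log(q_t/p_t)\le C_0t+\log(p_0/m_0)+\log(p_0/p_t).$$
The last term has nonpositive $\sigma_t$-integral. The middle term is bounded above, so we can truncate it from below and use weak $L^1$ convergence. With (4.10) this gives
$$\limsup_{t\to0}\int f_t\,\sigma_t\le\int\log\frac{p_0}{m_0}\,\sigma_0\le\operatorname{Ent}(\sigma_0|\rho_0)-\frac1T\int w(u)\,\sigma_0.\tag{4.11}$$

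**Step 5: comparison of terminal velocities.** We show that
$$\int w(u)\,\sigma_0\ge\int w(\psi)\,\sigma.\tag{4.12}$$

Let $\sigma'$ be a conjugate heat flow with $0\le\sigma'_t\le C\sigma_t$. With $u_j\downarrow u$ as above, (4.9) and (4.4) give
$$\sup_t\int(u_j-u)\,\sigma'_t\le C\Big(\int(u_j-u)\,m_0\,dV\Big)^{1/2}\longrightarrow0.$$
So $\int u\,\sigma'_t\to\int u\,\sigma'_0$. Approximating $u^r$ from above by smooth potentials gives $\limsup_{t\to0}\int\Phi_t(u^r)\,\sigma'_t\le\int u^r\sigma'_0$. Since $u_t\ge u-Ct$, the inequality (4.5) yields
$$e_r(\sigma'):=\int(u^r-u)\,\sigma'_0-\int(\Phi(u^r)-\psi)\,\sigma'_\varepsilon\ge0.$$
Applying this to $\sigma$ and to $C\rho-\sigma$, we get $0\le e_r(\sigma)\le Ce_r(\rho)$.

By Lemma 2.2(c) and the inequality $D(u^r)\ge D(u)$,
$$e_r(\rho)\le\int(u^r-u)\,\rho_0+\int\big[\chi(rv(u))-\chi(v(u))\big]dV_\vartheta.$$
Divide by $1-r$ and let $r\uparrow1$. By monotone and dominated convergence and (4.10), the right side tends to
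$$\int w(u)\chi'(w(u))\,\mathrm{MA}(u)-\int v(u)\chi'(v(u))\,dV_\vartheta.$$
This vanishes by Lemma 2.2(b). Hence $e_r(\sigma)=o(1-r)$.

The $\vartheta$-geodesic $u^r$ lies below the $\theta_0$-geodesic with the same endpoints. So $\Phi(u^r)\le\psi^r$ by Lemma 2.3, and
$$\int(u^r-u)\,\sigma_0-\int(\psi^r-\psi)\,\sigma\le o(1-r).$$
Dividing by $1-r$ and letting $r\uparrow1$ proves (4.12).

**Step 6: conclusion.** By the definition of $\rho$,
$$\int f\,\sigma=\operatorname{Ent}(\sigma|\rho)+\frac1{bT}\Big(G-\int w(\psi)\,\sigma\Big).$$
Relative entropy does not increase under Markov kernels and is weakly lower semicontinuous. Hence $\operatorname{Ent}(\sigma_0|\rho_0)\le\operatorname{Ent}(\sigma|\rho)$. Using (4.7) and (4.11), we find
$$\begin{aligned}\varepsilon\,\mathcal W_\tau(\theta_\psi,f)&\ge b\int f\,\sigma-\limsup_{t\to0}\int f_t\,\sigma_t\\&\ge(b-1)\operatorname{Ent}(\sigma|\rho)+\frac GT+\frac1T\Big(\int w(u)\,\sigma_0-\int w(\psi)\,\sigma\Big).\end{aligned}$$
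The last bracket is nonnegative by (4.12), and $b-1=\varepsilon\tau$. This proves (4.2). ∎

## 5. Proof of Theorem A

We keep the notation of §4. The following estimate is a variant of those in [GZ, DNL1].

**Lemma 5.1.** *Let $p>1$ and $0<\delta<1$. Suppose that $u\in\mathcal E^1(\theta_0)$, that $y$ is smooth and $(1-\delta)\theta$-psh, and that $\int e^{p(y-u)/\varepsilon}dV_\theta\le1$. Then $\Phi u\ge y-C$, with $C$ independent of $u$ and $y$.*

*Proof.* By decreasing approximation, we may assume that $u$ is a smooth Kähler potential. By Yau's theorem, solve
$$\theta_h^n=c\,(1+e^{(y-u)/\varepsilon})\theta^n,\qquad\sup h=0.$$
The constant $c\le1$ is uniformly bounded below, and $h$ is uniformly bounded by Kołodziej's estimate [Ko].

Write $\theta_t=(1-t/\varepsilon)\theta_0+(t/\varepsilon)\theta+dd^c\gamma_t$, with $\gamma$ smooth and $\gamma_0=0$. Put
$$y_t=(1-t/\varepsilon)u+(t/\varepsilon)(y+\delta h)-\gamma_t+nt\log t-At.$$
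Then $\theta_t+dd^cy_t\ge(t\delta/\varepsilon)\theta_h$. For a large uniform $A$, it follows that
$$\log\frac{(\theta_t+dd^cy_t)^n}{\theta_t^n}\ge n\log t+\frac{y-u}\varepsilon-C\ge\partial_ty_t.$$
The maximum principle gives $\Phi u\ge y_\varepsilon\ge y-C$. ∎

Write $u_T,\psi_T,G_T$ for the objects in Proposition 4.1.

**Proposition 5.2.** *We have $\liminf_{T\to\infty}G_T/T\ge\varepsilon(\mu_\tau^{\rm NA}-C\varepsilon)$, with $C$ as in Proposition 3.2.*

*Proof.* Pass to a sequence along which $G_T/T$ tends to its lower limit $g$.

**Step 1: a limit ray.** For $0\le s\le T$, let $U^T_s=(u_T)^{s/T}$, using the $\vartheta$-geodesic. The bound $d_1(0,u_T)\le CT$, together with (2.1) and (2.3), gives
$$U_s^T\le As,\qquad E_{\theta_0}(U_s^T)\ge-As,$$
with $A$ independent of $T$. A subsequence converges in $L^1_{\rm loc}$ to an $S^1$-invariant $\theta_0$-psh function $U$ on $X\times\{0<|z|<1\}$. We may assume that $U_s^T\to U_s$ in $L^1(X)$ for a.e. $s$. For every $s>0$, the slice $U_s$ dominates each cluster point of $U_s^T$. So all slices lie in $\mathcal E^1(\theta_0)$.

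Fix an $s$ at which the slices converge. Since $v_{\theta_0}(U_s^T)/s\ge v_\vartheta(u_T)/T$, the statements (4.1) and (2.4) give
$$\int\min(e^{-v_{\theta_0}(U_s)/s},K)\,dV_{\theta_0}\le1\quad\text{for every }K.$$
Thus $H_1(v_{\theta_0}(U_s)/s)\ge0$. On the other hand, Lemma 2.3 gives $\Phi U_s^T\le(\psi_T)^{s/T}$, so $H_b(v_\theta(\Phi U_s^T)/s)\le G_T/T$. By continuity of $\Phi$,
$$H_b\big(v_\theta(\Phi U_s)/s\big)-H_1\big(v_{\theta_0}(U_s)/s\big)\le g\quad\text{for a.e. }s.\tag{5.1}$$
This inequality is unchanged if we subtract $As$ from $U_s$. So we may assume $U\le0$. Then $U$ extends as a $\theta_0$-psh function across $z=0$.

**Step 2: test configurations.** The slices of $U$ have zero Lelong numbers. By Skoda's theorem, every multiplier ideal
$$\mathcal J(kU)=\{h:|h|^2e^{-kU}\in L^1_{\rm loc}\}$$
is therefore cosupported on $z=0$ and contains a power of $z$. These ideals are $\mathbb C^*$-invariant and algebraic.

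We use two facts from [BBJ, §5]. First, there is $k_0$ such that $\mathcal O((k+k_0)L')\otimes\mathcal J(kU)$ is globally generated for all divisible $k$. Second, $kU\le\log|\mathcal J(kU)|^2+O(1)$ near $z=0$.

Let $B_k$ be the divisor of $\mathcal J(kU)$ on a log resolution. Then $\mathcal L'=L'-B_k/(k+k_0)$ is a test configuration. Since $U\le0$, its potential $\varphi'$ satisfies
$$U_s\le\varphi'_s+O(1)\qquad(s\to\infty).\tag{5.2}$$

Let $\mathcal L$ be given by Proposition 3.2, and let $\varphi$ be its potential. The strict transform of $X\times\{0\}$ has nonpositive coefficient in $\mathcal L$. So $\varphi_s$ is uniformly bounded above on an open subset of $X$. Since the $\varphi_s$ are $\theta$-psh, they are uniformly bounded above on $X$.

**Step 3: a lower bound for $\Phi U_s$.** Put
$$I_1(s)=\int e^{(\varphi_s-\varphi'_s)/\varepsilon}dV_\theta,\quad I_2(s)=\int e^{(k+k_0)\varphi'_s-kU_s}dV_\theta,\quad I_3(s)=\int e^{-2U_s/\varepsilon}dV_\theta.$$
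For every $\delta>0$, the functions $e^{-\delta s}I_1$, $e^{-s}I_2$ and $e^{-Ns}I_3$ are integrable on $[1,\infty)$, where $N$ depends only on $U$ and $\varepsilon$. The reasons are as follows.

- For $I_1$, the inequality $\mathcal L-\mathcal L'\le\varepsilon K^{\log}$ gives $e^{(\varphi-\varphi')/\varepsilon}\le C\prod|z_E|^{-2a_E}$. After multiplication by $|z|^{2\delta-2}$ and by the Jacobian $\prod|z_E|^{2k_E}$, the exponents become $2(\delta e_E-1)>-2$.
- For $I_2$, this is the definition of $\mathcal J(kU)$.
- For $I_3$, the ideal $\mathcal J(2U/\varepsilon)$ contains a power of $z$.

Hence there is a sequence $s\to\infty$ along which (5.1) holds and
$$I_1\le e^{\delta s},\qquad I_2\le e^s,\qquad I_3\le e^{Ns}.$$

Fix $0<\delta<1$, and set
$$c_1=(1-\delta)\varepsilon,\qquad c_2=\frac{1-\delta}{k+k_0},\qquad c_3=\frac\varepsilon2(\delta+k_0c_2),\qquad c=c_1+c_2+c_3.$$
Then
$$(1-\delta)\varphi-U=c_1\frac{\varphi-\varphi'}\varepsilon+c_2\big((k+k_0)\varphi'-kU\big)+c_3\Big(-\frac{2U}\varepsilon\Big).$$
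As $k\to\infty$ we have $c\to\varepsilon(1-\delta/2)$. So we can choose $k$ with $c<\varepsilon$, $c_2\le\delta$ and $c_3\le\varepsilon\delta$. Along our sequence, Hölder's inequality gives
$$c\log\int e^{((1-\delta)\varphi_s-U_s)/c}dV_\theta\le\sum_ic_i\log I_i(s)\le A_1\delta s,$$
where $A_1=1+\varepsilon+\varepsilon N$ is independent of $\delta$ and $k$.

Apply Lemma 5.1 with $p=\varepsilon/c$ and $y=(1-\delta)\varphi_s-A_1\delta s$. Since $\varphi$ is bounded above, we get
$$\Phi U_s\ge\varphi_s-A_1\delta s-O(1).$$
Insert this and (5.2) in (5.1), and let $s\to\infty$. By Proposition 3.2,
$$g\ge H_b(\mathcal L)-H_1(\mathcal L')-A_1\delta\ge\varepsilon(\mu_\tau^{\rm NA}-C\varepsilon)-A_1\delta.$$
Finally let $\delta\to0$. ∎

Now combine Propositions 4.1 and 5.2 with $\varepsilon$ small. Rename $bT$ as $T$ and add a constant to $\psi$. This gives the following statement.

**Theorem 5.3.** *Let $\tau\ge0$ and $\delta>0$. There is a Kähler form $\theta\in2\pi c_1(L)$ with the following property. For every large $T$ there is a smooth Kähler potential $\psi$ such that $\rho=e^{-w(\psi)/T}\mathrm{MA}(\psi)$ has mass one and*
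$$\mathcal W_\tau(\theta_\psi,f)\ge\mu_\tau^{\rm NA}-\delta+\tau\operatorname{Ent}\big(e^f\mathrm{MA}(\psi)\,\big|\,\rho\big)$$
*for all smooth $f$ with $\int e^f\mathrm{MA}(\psi)=1$.*

By density, the inequality also holds for bounded normalized $f$ with $e^{f/2}\in W^{1,2}$.

In particular, $\mu_\tau(\theta_\psi)\ge\mu_\tau^{\rm NA}-\delta$. Together with Proposition 3.1, this proves **Theorem A**. ∎

## 6. Proof of Theorem B

We show that the rays of all nearly optimal test configurations pass close to the metrics of Theorem 5.3. Recall that the Mabuchi completion $(\mathcal E^2,d_2)$ is a CAT(0) space, with the geodesics used above [Da2].

**Lemma 6.1.** *Let $\psi$ be a smooth $\theta$-Kähler potential, let $T>0$, and put $y=w(\psi)/T$. Let $\ell$ and $\ell'$ be the rays of a pair $\Lambda$ starting at $0$ and at $\psi$, respectively. Let $x$ be the initial velocity of $\ell'$. Then*
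$$d_2(\psi,\ell_T)\le T\,\|x-y\|_{L^2(\mathrm{MA}(\psi))}.$$

*Proof.* Let $v^\psi(u)$ denote the initial velocity of the geodesic from $\psi$ to $u$. Let $u$ be a smooth Kähler potential, let $u'$ be a bounded potential, and put $Y=v^\psi(u')-v^\psi(u)$. Monotonicity of $v^\psi$ and (2.6) with base point $u$ give, for all $a\in\mathbb R$,
$$\int(a-Y)_+\,\mathrm{MA}(\psi)\le E(u+a)-E(P(u+a,u'))=\int(a-v^u(u'))_+\,\mathrm{MA}(u).$$
Both $Y$ and $v^u(u')$ have integral $E(u')-E(u)$. So the same comparison holds for every convex function. In particular, $\|Y\|_2\le d_2(u,u')$.

Taking $u=0$ and $u'=\ell'_s$ gives $d_2(0,\ell'_s)\ge\|sx+Ty\|_2$. Let $p_s$ be the point at fraction $r=T/(T+s)$ on the geodesic from $0$ to $\ell'_s$. The CAT(0) inequality gives
$$d_2(\psi,p_s)^2\le(1-r)T^2\|y\|_2^2+rs^2\|x\|_2^2-r(1-r)\|sx+Ty\|_2^2=\Big(\frac{Ts}{T+s}\Big)^2\|x-y\|_2^2.$$
Since $\ell'_s-\ell_{T+s}$ is bounded, convexity of the distance gives $d_2(p_s,\ell_T)\le r\,d_2(\ell'_s,\ell_{T+s})\to0$ as $s\to\infty$. ∎

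**A priori bounds.** Call $\Lambda$ *admissible* if $W_0(\Lambda)\le\bar S+1$. The trivial test configuration gives $\mu_\tau^{\rm NA}\le\bar S-\tau\log V$, and Jensen's inequality gives $\partial_bH_b\ge-\log V$. So $\Lambda$ is admissible whenever $W_\tau(\Lambda)\le\mu_\tau^{\rm NA}+1$.

Let $x$ be the initial velocity of $\ell^\Lambda$, for an admissible $\Lambda$. Its law does not depend on the base point. Put $p=n/(n-1)$, or take any $p>1$ if $n=1$. We claim that
$$\int e^{-px}dV\le A,\qquad x\le A\ \text{ a.e.},\tag{6.1}$$
for a constant $A$ independent of $\Lambda$.

The first bound follows from Proposition 3.1 at a fixed metric and the Sobolev inequality. Together with $\int e^{-x}dV=1$, it gives uniform $R,c>0$ with $\operatorname{vol}\{|x|\le R\}\ge c$. The function $a\mapsto\operatorname{vol}\{x\ge a\}^{1/n}$ is concave below $\operatorname{ess\,sup}x$ [BHJ, §5]. It drops by a definite amount on $[-R,R+1]$, so it vanishes beyond a uniform constant. This proves the second bound.

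**Proof of (1).** Let $\tau,\delta>0$, and take $\theta$, $T$ and $\psi$ from Theorem 5.3. Let $\Lambda$ be admissible, and let $x,y$ be as in Lemma 6.1. Proposition 3.1, Theorem 5.3 and Pinsker's inequality give
$$\|e^{-x}-e^{-y}\|_1\le\eta,\qquad\text{where }\ \eta^2=\frac2\tau\big(W_\tau(\Lambda)-\mu_\tau^{\rm NA}+\delta\big).$$

We next bound $y$ from above. Below, $C$ depends only on $(X,L)$. Put $M=\max(0,\sup\psi/T)$, so that $y\le M$. By (2.1) and Lemma 2.2(b),
$$\sup\psi\le C\,d_1(0,\psi)+C_\theta=CT\|y\|_1+C_\theta.$$
Thus $M\le C\|y\|_1+1$ for large $T$. By (6.1), the set $\{y>A+1\}$ has measure at most $C\eta$. Also $\int y_-\le\int e^{-y}=1$. Hence $\|y\|_1\le C+C\eta M$. It follows that $M\le C$ once $\eta\le\eta_0(X,L)$.

In that case $x$ and $y$ are both bounded above, so $|x-y|^2\le C|e^{-x}-e^{-y}|$. Lemma 6.1 gives
$$d_2(\psi,\ell^\Lambda_T)\le CT\eta^{1/2}.$$
Apply this to two admissible pairs $\Lambda,\Lambda'$ with the same $\psi$. Let $T\to\infty$ and then $\delta\to0$. We obtain
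$$d(\ell^\Lambda,\ell^{\Lambda'})^4\le\frac C\tau\big(W_\tau(\Lambda)+W_\tau(\Lambda')-2\mu_\tau^{\rm NA}\big).\tag{6.2}$$
If $\eta>\eta_0$ for one of the pairs, the same estimate holds after enlarging $C$, because (6.1) bounds the speeds of both rays.

By (6.2), all minimizing sequences are Cauchy and have a common limit $\ell^\tau$. Letting $\Lambda'$ run through one of them gives the estimate in (1), for every admissible $\Lambda$.

**Proof of (2).** Automorphisms of $(X,L)$ preserve $W_\tau$ and act isometrically on rays, so they fix $\ell^\tau$. The finite energy non-Archimedean metrics form a complete space that embeds isometrically in the space of $d_1$-rays (see [BJ]). Its image is therefore closed, and it contains $\ell^\tau$.

Finally, $\|v(u)-v(u')\|_1\le E(u)+E(u')-2E(P(u,u'))=d_1(u,u')$. So the initial velocities of a minimizing sequence converge in $L^1$, and (6.1) passes to the limit.

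**Proof of (3).** Write $\mathrm{Ent}(\Lambda)=\partial_bH_b(\mathcal L)$. By (6.1), it is bounded on admissible pairs. The function $\tau\mapsto\mu_\tau^{\rm NA}$ is concave. So
$$e_\tau=(\mu_\tau^{\rm NA}-\mu_0^{\rm NA})/\tau$$
increases to a finite limit $e_0$ as $\tau\downarrow0$. Every $W_0$-minimizing sequence satisfies $\liminf\mathrm{Ent}(\Lambda_j)\ge e_0$.

Choose $\tau_j\downarrow0$ and $\Lambda_j$ with $W_{\tau_j}(\Lambda_j)\le\mu_{\tau_j}^{\rm NA}+\tau_j^2$. This sequence is $W_0$-minimizing and satisfies $\mathrm{Ent}(\Lambda_j)\le e_0+\tau_j$. Hence $\mathrm{Ent}(\Lambda_j)\to e_0$.

For any $W_0$-minimizing sequence with $\mathrm{Ent}(\Lambda_j)\to e_0$, the estimate in (1) gives
$$\limsup_{j\to\infty}d(\ell^{\Lambda_j},\ell^\tau)^4\le C(e_0-e_\tau).$$
The right side tends to zero with $\tau$. So the sequence is Cauchy, and its limit is $\lim_{\tau\downarrow0}\ell^\tau$. ∎

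## 7. Proof of Theorem C

Let $\omega_1,\omega_2$ be $\mu^\lambda$-cscK metrics in the same class, with Killing fields $\xi_1,\xi_2$. Put $\tau=-\lambda\ge0$.

By [I1, Theorem A(1)], the connected centralizer of $\xi_i$ in the reduced automorphism group is the complexification of a compact group of isometries of $\omega_i$. Hence $\omega_i$ is invariant under a maximal compact torus of the reduced automorphism group whose Lie algebra contains $\xi_i$. Maximal compact tori are conjugate. After moving $\omega_2$ by an automorphism, we may assume that the two tori are the same torus $\mathbb T$.

For a $\mathbb T$-invariant metric $\omega$ and $\xi\in\operatorname{Lie}\mathbb T$, let $f_{\omega,\xi}$ be the potential of $\xi$, normalized by $\int e^{f_{\omega,\xi}}dV_\omega=1$. The number
$$\mathcal V(\xi)=\mathcal W_\tau(\omega,f_{\omega,\xi})$$
does not depend on $\omega$. Indeed, up to an additive constant it is the logarithm of the μ-volume functional of [I1, §3.3].

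The functional $\mathcal W_\tau(\omega_1,\cdot)$ is strictly convex in the probability density $g=e^f$. This holds because $\int|\partial g|^2/g$ is strictly convex on probability densities and $\tau\ge0$. The $\mu^\lambda$-cscK equation says that $f_{\omega_1,\xi_1}$ is a critical point, so it is the unique minimizer. If $\xi_1\ne\xi_2$, then
$$\mathcal V(\xi_1)=\mathcal W_\tau(\omega_1,f_{\omega_1,\xi_1})<\mathcal W_\tau(\omega_1,f_{\omega_1,\xi_2})=\mathcal V(\xi_2).$$
By symmetry $\mathcal V(\xi_2)<\mathcal V(\xi_1)$, a contradiction. So $\xi_1=\xi_2$, and Lahdili's uniqueness theorem for a fixed vector field [La] completes the proof. ∎
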